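\documentclass[11pt]{amsart}

\begin{document}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sym}{\mathrm{Sym}}

\pagestyle{plain}
\title{A finitely presented group with the fixed point property in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
{
\renewcommand{\thelemma}{\arabic{lemma}}
A countable group has Kazhdan's property (T) when each of its isometric actions on a Hilbert space fixes a point, that is, when its first cohomology vanishes in every unitary representation. Garland~\cite{Ga} discovered in 1973 that for cocompact $p$-adic lattices cohomology continues to vanish in higher degrees, up to the rank. This was extended to other groups acting on buildings by Dymara--Januszkiewicz~\cite{DJ}, to Banach coefficients by Oppenheim~\cite{Op1}, and to arithmetic groups such as $\SL_n(\Z)$ by Bader--Sauer~\cite{BS}. Following~\cite{BS}, a group has \emph{property $[\mathrm{T}_n]$} if its cohomology in degrees $1,\dots,n$ vanishes in every unitary representation. In all these results the range of degrees is limited by the rank.

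Chatterji and Kassabov~\cite{CK,CK2} showed that a finitely presented group can behave like a lattice of infinite rank, and so fail to act on any ``reasonable'' space, if it is built from a ring containing matrices of every size. This suggests asking for one infinite finitely presented group whose cohomology vanishes in \emph{all} positive degrees, for all reasonable coefficients. We give an explicit example. Let
$$
L=\F_2\langle s_0,s_1,t_0,t_1\rangle/(t_is_j=\delta_{ij},\ s_0t_0+s_1t_1=1)
$$
be Leavitt's ring, and let $\Gamma=L^\times$ be its group of units.

\begin{thm}\label{main}
The group $\Gamma$ is infinite and finitely presented, and
$$
H^n(\Gamma;E)=0\quad\text{for all }n\geq1
$$
whenever $E$ is a Banach space of non-trivial type carrying a uniformly bounded representation of $\Gamma$.
\end{thm}

This is ordinary, unreduced cohomology, and $E$ may have invariant vectors. A Banach space has non-trivial type if it does not contain the spaces $\ell_1^n$ with uniformly bounded distortion. Examples are the uniformly convex spaces, and in particular $L^p$ for $1<p<\infty$. The hypothesis is sharp, see Remark~\ref{sharp}.

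\begin{cor}\label{cor}
There is an infinite finitely presented group which has property $[\mathrm{T}_n]$ for every $n$, fixes a point in every isometric action on a Banach space of non-trivial type, and has no non-trivial action by homeomorphisms on a compact manifold or on a contractible manifold.
\end{cor}

As far as we know, the existence of an infinite finitely presented group with $[\mathrm{T}_n]$ for all $n$ was open. Infinitely presented examples are due to Fournier-Facio and come from small cancellation theory.\footnote{We have not been able to consult this recent work, nor that of Khanh mentioned below. No proof here depends on either.} For the regular representation alone, Sauer and Thumann~\cite{ST} proved vanishing of homology in all degrees for Thompson-like groups. In degree one, property (T) for $\Gamma$ is a case of the theorem of Ershov and Jaikin-Zapirain~\cite{EJ}, and the first infinite groups with the fixed point property for all spaces of non-trivial type were found by Lafforgue~\cite{La}. We understand that Khanh has recently shown $\Gamma$ to be acyclic and finitely presented. We prove these two facts for completeness and claim no novelty for them.

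Since $L\cong\Mat_m(L)$ for all $m$, the group $\Gamma$ contains many commuting copies of itself, its \emph{corners}. A stability argument shows that a cohomology class of lowest degree is detected on the corners. On the diagonal copy of $\Gamma$ in $\GL_m(L)$, such a class is a sum of $m$ pieces, one for each member of a frame of rank one idempotents in $\Mat_m(\F_2)$. Every frame gives such a decomposition, and the new observation is that these decompositions are incompatible: averaging over all frames multiplies the class by an operator whose spectral radius is exponentially small in $m$.

The paper is organized as follows. Section~\ref{ring} collects what we need about $L$, and Section~\ref{corners} builds a contractible complex from its idempotents. Section~\ref{fp} treats trivial coefficients and finite presentation. Section~\ref{banach} studies the projections onto the fixed vectors of the corners, and Section~\ref{proofs} assembles the proof.
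}

\section{Leavitt's ring}\label{ring}

Write $\EL_n(L)$ for the group generated by the elementary matrices $x_{ij}(r)$, and $\St_n(L)$ for the Steinberg group. We use the following known facts.

\begin{thm}\label{facts}
(a) For every non-zero $r\in L$ there are $a,b\in L$ with $arb=1$.

(b) Every non-zero finitely generated projective right $L$-module is isomorphic to $L$. Thus every non-zero idempotent is a product $xy$ with $yx=1$.

(c) $K_i(L)=0$ for all $i\geq1$. Hence the stable group $\GL_\infty(L)$ is acyclic.

(d) $\GL_n(L)=\EL_n(L)$ for $n\geq3$.

(e) $\St_4(L)$ is finitely presented.
\end{thm}

Part (a) is in~\cite{Le}, part (b) in~\cite{Be} and part (c) in~\cite{ABC}. By~\cite[\S2]{AGP}, for a purely infinite simple ring such as $L$, the group $\GL_n$ is generated by elementary and diagonal matrices, and $K_1$ is the abelianization of the unit group. Together with (c) and Whitehead's lemma this gives (d). Part (e) holds for every finitely presented ring, by~\cite{KMcC}.

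For a binary word $u=u_1\dots u_\ell$ put $s_u=s_{u_1}\cdots s_{u_\ell}$ and $t_u=t_{u_\ell}\cdots t_{u_1}$. The monomials $s_ut_v$ span $L$. We have $t_us_u=1$, and $t_us_v=0$ unless one of the words $u,v$ is a prefix of the other. The next lemma is a form of general position.

\begin{lemma}\label{generic}
Let $r_1,\dots,r_k\in L$ be non-zero. There are a column $y$ and a row $z$ of length $k$, with entries in $L$, such that $yr_iz\in\GL_k(\F_2)$ for every $i$.
\end{lemma}

\begin{proof}
Choose infinite binary words $\omega_1,\dots,\omega_k$ such that all the tails of all these words are pairwise distinct. Let $\omega|N$ be the prefix of $\omega$ of length $N$. For fixed $u,v$ and large $N$, the product $t_{\omega_i|N}\,s_ut_v\,s_{\omega_j|N}$ equals $1$ if $i=j$ and $u=v$ is a prefix of $\omega_i$, and equals $0$ otherwise.

Choose $a_i,b_i$ with $a_ir_ib_i=1$, and put $y_i=t_{\omega_i|N}a_i$ and $z_i=b_is_{\omega_i|N}$. For large $N$ and every $r\in\{r_1,\dots,r_k\}$ we get
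$$
y_irz_j=\delta_{ij}\lambda_i(r),\qquad\text{where }\lambda_i(r)\in\F_2\text{ and }\lambda_i(r_i)=1.
$$
Take $k$ distinct words $u$ of equal length. The column $x'$ of the $t_u$ and the row $x$ of the $s_u$ satisfy $x'x=I_k$. Let $M_1,\dots,M_k$ be a basis of a subfield $\F_{2^k}\subset\Mat_k(\F_2)$, and put $y=\sum_ix'y_i$ and $z=\sum_iz_ixM_i$. Then $yrz=\sum_i\lambda_i(r)M_i$ is a non-zero element of this field.
\end{proof}

\section{The group $\Gamma$ and its corners}\label{corners}

For idempotents of $L$ we write $e\leq f$ if $ef=fe=e$, and we call $e,f$ orthogonal if $ef=fe=0$.

\begin{defi}
The \emph{corner} of a non-zero idempotent $e$ is
$$
\Gamma(e)=\{g\in\Gamma: g=ege+1-e\}.
$$
If $e=xy$ and $yx=1$, then $g\mapsto xgy+1-e$ is an isomorphism $\Gamma\to\Gamma(e)$. When $e\neq1$ we call this map a \emph{corner embedding}. A \emph{decomposition} of length $k$ is a tuple $(f_1,\dots,f_k)$ of non-zero orthogonal idempotents with sum $1$.
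\end{defi}

\begin{lemma}\label{conj}
(a) Decompositions of every length $k$ exist, and each identifies $\Gamma$ with $\GL_k(L)$. In particular $\Gamma$ is infinite and finitely generated.

(b) Two decompositions of length $k$ are conjugate under $\Gamma$. The stabilizer of $(f_1,\dots,f_k)$ is $\Gamma(f_1)\times\dots\times\Gamma(f_k)\cong\Gamma^k$.

(c) Any two corner embeddings are conjugate, and a composition of corner embeddings is again one.
\end{lemma}

\begin{proof}
Existence follows by iterating $1=s_0t_0+s_1t_1$. Write $f_i=x_iy_i$ with $y_ix_i=1$. Then $y_ix_j=\delta_{ij}$, so $r\mapsto(y_irx_j)$ is an isomorphism $L\to\Mat_k(L)$. Finite generation follows from Theorem~\ref{facts}(d).

Given a second decomposition $f_i'=x_i'y_i'$, the unit $\sum_i x_i'y_i$ conjugates $f_i$ to $f_i'$, and conjugates the embedding given by $(x_i,y_i)$ to the one given by $(x_i',y_i')$. The stabilizer consists of the diagonal matrices. Finally, the embeddings given by $(x,y)$ and $(x',y')$ compose to the one given by $(xx',y'y)$.
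\end{proof}

Since $eLe\cong L$, the lemma also applies inside every corner.

Let $X$ be the order complex of the poset of idempotents other than $0$ and $1$. It is an analog of Charney's split building~\cite{Ch}. The group $\Gamma$ acts on $X$ by conjugation. A $p$-simplex $e_0<\dots<e_p$ amounts to the decomposition $(e_0,e_1-e_0,\dots,1-e_p)$. So there is exactly one orbit of $p$-simplices, with stabilizer $\Gamma^{p+2}$.

\begin{prop}\label{contractible}
The complex $X$ is contractible.
\end{prop}

\begin{proof}
Let $\Sigma$ be a finite set of vertices, and apply Lemma~\ref{generic} to $\Sigma\cup\{1\}$. Put $y_i=t_iy$ and $z_i=zs_i$ for $i=0,1$. The matrices $yez$ have scalar entries, so $y_iez_j=\delta_{ij}\,yez$ for $e\in\Sigma\cup\{1\}$. For such $e$ define
$$
e'=e-ez_0(y_0ez_0)^{-1}y_0e.
$$
This is an idempotent with $e'\leq e$. Acting by left multiplication on $L$, it has image $eL\cap\ker y_0$ and kernel $(1-e)L+z_0L^k$. Hence $e\leq f$ implies $e'\leq f'$. Also $e'\neq0$ because $y_1e'z_1=yez$ is invertible, and $1'\neq1$ because $y_01'=0$.

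We thus have order preserving maps from $\Sigma$ to the poset with $e\geq e'\leq1'$. Comparable maps are homotopic, so the subcomplex spanned by $\Sigma$ is null-homotopic in $X$.
\end{proof}

\section{Trivial coefficients and finite presentation}\label{fp}

The first result is a homological stability argument, like the one used by Szymik and Wahl~\cite{SW} for Thompson's group $V$.

\begin{prop}\label{acyclic}
$H_n(\Gamma;\Z)=0$ for all $n\geq1$.
\end{prop}

\begin{proof}
Assume the claim in degrees $0<q<n$. The action on $X$ gives a spectral sequence $E^1_{pq}=H_q(\Gamma^{p+2})\Rightarrow H_{p+q}(\Gamma)$, see~\cite[VII.7]{Br}. The rows $0<q<n$ vanish. The row $q=0$ has one copy of $\Z$ in each degree, with differentials alternately $0$ and the identity, so it is exact in positive degrees. Therefore $H_n(\Gamma^2)=H_n(\Gamma)\oplus H_n(\Gamma)$ maps onto $H_n(\Gamma)$.

By Lemma~\ref{conj}(c), all corner embeddings induce the same endomorphism $\iota$ of $H_n(\Gamma)$, and $\iota^2=\iota$. We have just seen that $\iota$ is onto, so it is the identity. The inclusions $\GL_k(L)\to\GL_{k+1}(L)$ become corner embeddings when both groups are identified with $\Gamma$. Hence $H_n(\Gamma)=H_n(\GL_\infty(L))=0$.
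\end{proof}

\begin{prop}\label{presented}
The group $\Gamma$ is finitely presented.
\end{prop}

\begin{proof}
We first show that a corner embedding factors through a finitely presented group. It suffices to treat $\GL_3(L)\to\GL_4(L)$. Let $S$ be the image of $\St_3(L)$ in $\St_4(L)$, and let $K$ be the kernel of the surjection $S\to\GL_3(L)$. The group $S$ normalizes the subgroup generated by the $x_{i4}(r)$ and the subgroup generated by the $x_{4i}(r)$. Both inject into $\GL_4(L)$, so $K$ centralizes both. They generate $\St_4(L)$, so $K$ is central. As $S$ is perfect, $K$ is a quotient of $H_2(\Gamma;\Z)=0$. Thus the embedding factors through $\St_4(L)$.

The complex $X$ is simply connected, with one orbit each of vertices, edges and triangles, and its edge stabilizers are finitely generated. By Brown's theorem~\cite{Br2}, $\Gamma$ is a quotient of $(B_1\times B_2)*\Z$ by finitely many relations, where $B_1\times B_2$ is a vertex stabilizer. The corners $B_i$ are finitely generated, so $\Gamma$ is a quotient of $B_1*B_2*\Z$ by a finite set $W$ of relators.

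Factor the inclusions as $B_i\to S_i\to\Gamma$ with $S_i$ finitely presented. Let $\widetilde\Gamma$ be the quotient of $S_1*S_2*\Z$ by the image of $W$. The natural maps $\Gamma\to\widetilde\Gamma\to\Gamma$ compose to the identity, and a retract of a finitely presented group is finitely presented.
\end{proof}

\section{Actions of $\Gamma$ on Banach spaces}\label{banach}

Throughout this section $\pi$ is an isometric representation of $\Gamma$ on a Banach space $E$ of non-trivial type. By a theorem of Pisier~\cite{Pi}, this hypothesis means that for some $p>1$ and $C$ we have
\begin{equation}\label{type}
\mathbb{E}\Big\|\sum_i\pm\xi_i\Big\|\leq C\Big(\sum_i\|\xi_i\|^p\Big)^{1/p}
\end{equation}
for all finite families in $E$, with independent uniform signs. Let $w_k\leq1$ be the norm of the Walsh transform
$$
(Wf)(b)=2^{-k}\sum_{a\in\F_2^k}(-1)^{a\cdot b}f(a)
$$
on $L^2(\F_2^k;E)$, where $\F_2^k$ has the uniform probability measure. It is the same for $E$ and $E^*$.

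\begin{thm}[Bourgain~\cite{Bo}]\label{bourgain}
There are constants $C,c>0$, depending on $E$, with $w_k\leq C2^{-ck}$ for all $k$.
\end{thm}

Indeed, Bourgain proves that for some $1<r\leq2$ the Fourier transform of the Cantor group is bounded from $L^r(E)$ to $\ell^{r'}(E)$, which gives $c=1/r'$.

An \emph{average over} a subgroup $H$ is a convex combination of operators $\pi(h)$ with $h\in H$. The next result combines Lafforgue's use of the Fourier transform~\cite{La} with the method of angles between subgroups~\cite{DJ,EJ,Op2}.

\begin{prop}\label{kazhdan}
There is an average $T$ over $\Gamma$ whose powers converge in norm to a projection $P$ onto $E^\Gamma$, and $P\pi(g)=P$ for all $g\in\Gamma$. Moreover, there is a finite set $F\subset\Gamma$ such that
$$
\|\xi-P\xi\|\leq6\max_{g\in F}\|\xi-\pi(g)\xi\|\quad\text{for all }\xi\in E.
$$
\end{prop}

\begin{proof}
Choose $k$ with $\varepsilon:=5k^2w_k\leq1/100$, and identify $\Gamma$ with $\EL_3(\Mat_k(L))$. Let $M\subset L$ be the span of $1,s_0,s_1,t_0,t_1$, and consider the finite subgroups
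$$
A_1=x_{12}(\Mat_k(\F_2)),\quad A_2=x_{23}(\Mat_k(\F_2)),\quad A_3=x_{31}(\Mat_k(M)).
$$
Their iterated commutators contain $x_{ij}(\Mat_k(M))$ for all $i\neq j$, so they generate $\Gamma$. For a finite subgroup $A$ let $p_A$ be the uniform average over $A$, and put $p_i=p_{A_i}$.

Let $A,A'$ be two of the three subgroups. They generate a finite group $AA'Z$, where $Z=[A,A']$ is central. The uniform average over it is $q=p_Ap_{A'}p_Z$. The group $Z$ is generated by at most $5k^2$ involutions $\zeta=x_{il}(rE_{\alpha\beta})$, where $r$ runs through a basis of $M$ or $r=1$, and the $E_{\alpha\beta}$ are the matrix units of $\Mat_k(\F_2)$. Since $E_{\alpha\gamma}E_{\gamma'\beta}=\delta_{\gamma\gamma'}E_{\alpha\beta}$, for each $\zeta$ there are copies $A_0\leq A$ and $A_0'\leq A'$ of $\F_2^k$ such that $[a,b]=\zeta^{a\cdot b}$ for $a\in A_0$ and $b\in A_0'$.

Given $\xi$, let $\eta=\frac12(1-\pi(\zeta))p_{A'}\xi$ and $f(a)=\pi(a)\eta$. Then $\eta$ is fixed by $A'$ and $\pi(\zeta)\eta=-\eta$, so $(Wf)(b)=\pi(b)p_{A_0}\eta$. Hence
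$$
\|p_A\eta\|\leq\|p_{A_0}\eta\|\leq w_k\|\xi\|.
$$
The operator $1-p_Z$ is a sum of at most $5k^2$ terms, each a contraction times some $\frac12(1-\pi(\zeta))$. Therefore
$$
\|p_Ap_{A'}-q\|\leq\varepsilon .
$$

Put $\delta(\xi)=\max_i\|\xi-p_i\xi\|$. The identity
$$
(1-q)\xi=(1-p_Ap_{A'})\xi+(p_Ap_{A'}-q)(1-q)\xi
$$
gives $\|(1-q)\xi\|\leq4\delta(\xi)$. The operator $p_Ap_{A'}-p_{A'}p_A$ has norm at most $2\varepsilon$ and vanishes on the image of $q$. So for all $i,j$,
$$
\|(1-p_i)p_j\xi\|\leq\|(1-p_i)\xi\|+8\varepsilon\delta(\xi),
$$
and in particular $\delta(p_j\xi)\leq2\delta(\xi)$.

Let $T=p_1p_2p_3$, and apply its three factors to $\xi$ in turn. The $i$-th displacement is zero just after $p_i$ is applied, and at most two factors follow. Hence
$$
\delta(T\xi)\leq8\varepsilon(2+4)\delta(\xi)\leq\delta(\xi)/2.
$$
Also $\|T\xi-\xi\|\leq3\delta(\xi)$. Thus the powers of $T$ converge in norm to a projection $P$ onto $E^\Gamma$, and $\|\xi-P\xi\|\leq6\delta(\xi)$. We may take $F=A_1\cup A_2\cup A_3$. The same argument applies to $T^*=p_3^*p_2^*p_1^*$ on $E^*$. It shows that the image of $P^*$ consists of invariant vectors, which means that $P\pi(g)=P$.
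\end{proof}

Applying this to a corner $\Gamma(e)\cong\Gamma$, we get an average $T_e$ over $\Gamma(e)$ and a projection $P_e=\lim_j T_e^j$ onto $E^{\Gamma(e)}$, of norm at most one.

\begin{lemma}\label{proj}
(a) The operator $1-T_e$ is invertible on $\ker P_e$.

(b) $\pi(g)P_e\pi(g)^{-1}=P_{geg^{-1}}$ for all $g\in\Gamma$.

(c) If $e\leq f$ then $P_eP_f=P_fP_e=P_f$. If $e$ and $f$ are orthogonal then $P_e$ and $P_f$ commute.

(d) If $a,b,c$ are non-zero orthogonal idempotents, then $P_{a+c}P_{b+c}=P_{a+b+c}$.
\end{lemma}

\begin{proof}
On $\ker P_e$ the powers of $T_e$ tend to $0$ in norm, which gives (a). Let $P'$ be any projection onto $E^{\Gamma(e)}$ with $P'\pi(g)=P'$ for all $g\in\Gamma(e)$. Since $P_e$ is a limit of averages, $P'=P'P_e=P_e$. This uniqueness gives (b). Part (c) holds because $\Gamma(e)\leq\Gamma(f)$ in the first case, and the two corners commute in the second.

Part (d) is modelled on Olshanski's multiplicativity theorems for infinite-dimensional groups. Put $f=a+b+c$, and let $\xi$ be fixed by $\Gamma(b+c)$. Fix a splitting $c=c'+c''$ into non-zero orthogonal idempotents. For any $m$, split further as $c'=c_1+\dots+c_m$ and $c''=c_{m+1}+\dots+c_{2m}$, and put $c_0=a$. Then $\Gamma(a+c)\cong\GL_{2m+1}(L)$ contains the group $\Sym\{0,\dots,2m\}$ of permutation matrices. Those fixing $0$ lie in $\Gamma(c)$ and fix $\xi$.

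For $1\leq j\leq2m$ let $\xi_j$ be the image of $\xi$ under the transposition $(0\,j)$. This vector is fixed by $\Gamma(f-c_j)$, and $\Sym\{1,\dots,2m\}$ permutes the $\xi_j$ according to their indices. Put
$$
u_m'=\frac1m\sum_{j=1}^m\xi_j,\qquad u_m''=\frac1m\sum_{j=1}^m\xi_{m+j}.
$$
Using the transpositions $(j,m+j)$, we see that the norm of $\sum_j\pm(\xi_j-\xi_{m+j})$ does not depend on the signs. By~\eqref{type} it follows that $\|u_m'-u_m''\|\to0$.

Now $u_m'$ is fixed by $\Gamma(f-c')$ and $u_m''$ by $\Gamma(f-c'')$. These two corners generate $\Gamma(f)$: the idempotents $c',a+b,c''$ identify $\Gamma(f)$ with $\EL_3(L)$, and the two corners with its two consecutive $2\times2$ blocks. Hence $\|\pi(g)u_m'-u_m'\|\to0$ for each $g\in\Gamma(f)$, and Proposition~\ref{kazhdan} gives $\|u_m'-P_fu_m'\|\to0$.

Since $u_m'$ is an average of $\xi$ over $\Gamma(a+c)$, we have $P_fu_m'=P_f\xi$ and $P_{a+c}u_m'=P_{a+c}\xi$. Therefore
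$$
P_{a+c}\xi-P_f\xi=P_{a+c}(u_m'-P_fu_m')\longrightarrow0,
$$
so $P_{a+c}\xi=P_f\xi$. Applying this to $\xi=P_{b+c}\eta$ for arbitrary $\eta$ proves (d).
\end{proof}

For an idempotent $e\neq0,1$ we define the projection
$$
Q_e=(1-P_e)P_{1-e},
$$
which has norm at most $2$. If $e$ and $f$ are orthogonal, then $f\leq1-e$, so $P_{1-e}(1-P_f)=0$ and $Q_eQ_f=0$.

A set of orthogonal idempotents in $\Mat_m(\F_2)$ has at most $m$ non-zero members. Nevertheless the mean of the $Q_e$ is far smaller than $1/m$, in the sense of the next lemma. In a Hilbert space this is an instance of the Hoffman--Lov\'asz eigenvalue bound~\cite{Lo}.

\begin{lemma}\label{small}
Identify $L$ with $\Mat_m(L)$, where $m\geq2$. Let $\overline Q$ be the mean of the $Q_e$ over all rank one idempotents $e\in\Mat_m(\F_2)$. Then $\|\overline Q^{\,2}\|\leq192\,w_m$.
\end{lemma}

\begin{proof}
A rank one idempotent is uniquely a product $v\phi$ of a column and a row with $\phi v=1$. Put $Q_{v,\phi}=Q_{v\phi}$ if $\phi v=1$, and $Q_{v,\phi}=0$ if $\phi v=0$. The mean of $Q_{v,\phi}$ over all pairs $(v,\phi)$ is $\rho\overline Q$, where $\rho=(1-2^{-m})/2\geq1/4$.

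Two idempotents $v\phi$ and $u\psi$ are orthogonal exactly when $\phi u=\psi v=0$. So for all pairs,
$$
\big(1+(-1)^{\phi u}\big)\big(1+(-1)^{\psi v}\big)\,Q_{v,\phi}Q_{u,\psi}=0.
$$
Taking the mean over $v,\phi,u,\psi$ gives
$$
\rho^2\overline Q^{\,2}=-\,\mathbb{E}\Big[\big((-1)^{\phi u}+(-1)^{\psi v}+(-1)^{\phi u+\psi v}\big)Q_{v,\phi}Q_{u,\psi}\Big].
$$
Each of the three scalar kernels defines an operator of norm at most $w_m$ on $L^2(\F_2^m\times\F_2^m;E)$, since it is a Walsh transform in one variable combined with a mean or a Walsh transform in the other. The corresponding term on the right is the composition of $\xi\mapsto(Q_{u,\psi}\xi)_{u,\psi}$, of this operator, and of $f\mapsto\mathbb{E}\,Q_{v,\phi}f(v,\phi)$. The two outer maps have norm at most $2$. Hence $\rho^2\|\overline Q^{\,2}\|\leq12w_m$.
\end{proof}

\section{Proof of the main results}\label{proofs}

We begin with the bottom row of the equivariant spectral sequence of $X$. The representation $E$ is as in Section~\ref{banach}.

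\begin{lemma}\label{row}
The complex of $\Gamma$-equivariant simplicial cochains on $X$ with values in $E$ is exact in positive degrees.
\end{lemma}

\begin{proof}
For an equivariant $p$-cochain $\varphi$ with $p\geq1$, define
$$
h\varphi(e_0,\dots,e_{p-1})=P_{e_0}\varphi(z,e_0,\dots,e_{p-1}),
$$
where $z$ is any idempotent with $0<z<e_0$. The group $\Gamma(e_0)$ fixes each $e_i$ and is transitive on the choices of $z$, so the choice does not matter. By Lemma~\ref{proj}(b), $h\varphi$ is equivariant.

Let $\sigma=(e_0<\dots<e_p)$, let $\sigma_i$ be the face omitting $e_i$, and fix $0<z<e_0$. Since $\Gamma(e_0)$ fixes $\varphi(\sigma)$, we have
\begin{align*}
hd\varphi(\sigma)&=\varphi(\sigma)-\sum_{i=0}^p(-1)^iP_{e_0}\varphi(z,\sigma_i),\\
dh\varphi(\sigma)&=P_{e_1}\varphi(z,\sigma_0)+\sum_{i=1}^p(-1)^iP_{e_0}\varphi(z,\sigma_i).
\end{align*}
The vector $\varphi(z,\sigma_0)$ is fixed by $\Gamma(e_1-z)$. Lemma~\ref{proj}(d), with $a=z$, $b=e_1-e_0$ and $c=e_0-z$, shows that $P_{e_0}$ and $P_{e_1}$ agree on it. So $hd\varphi+dh\varphi=\varphi$.
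\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion is contained in Lemma~\ref{conj}(a) and Proposition~\ref{presented}. For the second, an equivalent norm makes the representation isometric and keeps the type non-trivial. Let $n\geq1$, and assume by induction that $H^q(\Gamma;E)=0$ for $0<q<n$ and all isometric representations on spaces of non-trivial type. This class contains the closed invariant subspaces of its members.

Let $\alpha\in H^n(\Gamma;E)$, and write $\alpha_H$ for its restriction to a subgroup $H$. An operator on $E$ commuting with $H$ acts on $H^n(H;E)$, compatibly with further restriction. For $e\neq0,1$ put $G_e=\Gamma(e)\times\Gamma(1-e)$.

\smallskip
\emph{Step 1: if $\alpha_{G_e}=0$ then $\alpha=0$.}
The induction hypothesis and the Hochschild--Serre spectral sequence give $H^q(\Gamma^k;E)=0$ for $0<q<n$, for any isometric action of $\Gamma^k$ on $E$. As $X$ is contractible, there is a spectral sequence
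$$
E_1^{pq}=H^q(\Gamma^{p+2};E)\Rightarrow H^{p+q}(\Gamma;E).
$$
Its rows $0<q<n$ vanish, and $E_2^{n,0}=0$ by Lemma~\ref{row}. So restriction to the vertex stabilizer $G_e$ is injective in degree $n$.

\smallskip
\emph{Step 2: splitting $\alpha$ along a decomposition.}
Let $(e_1,\dots,e_m)$ be a decomposition with stabilizer $G=\prod_j\Gamma(e_j)$. The projections $P_{e_j}$ commute with each other and with $G$. They split $E$ into invariant summands $E_J$, for $J\subset\{1,\dots,m\}$, where $P_{e_j}$ is $0$ on $E_J$ if $j\in J$ and is the identity otherwise.

The group $G$ acts trivially on $E_\emptyset$ and is acyclic by Proposition~\ref{acyclic}. So $H^n(G;E_\emptyset)=0$.

If $j\in J$, then $H^q(\Gamma(e_j);E_J)=0$ for all $q<n$, including $q=0$. By Hochschild--Serre, restriction is therefore an isomorphism
\begin{equation}\label{HS}
H^n(G;E_J)\cong H^n(\Gamma(e_j);E_J)^{\prod_{i\neq j}\Gamma(e_i)}.
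\end{equation}
Suppose that $J$ contains another index $i$. The operator $1-T_{e_i}$ kills the right hand side of~\eqref{HS}, because $T_{e_i}$ is an average over $\Gamma(e_i)$. It also acts invertibly on $H^n(\Gamma(e_j);E_J)$, by Lemma~\ref{proj}(a). So $H^n(G;E_J)=0$ when $|J|\geq2$.

Only the summands $E_{\{j\}}$ remain, and we conclude that
\begin{equation}\label{sum}
\alpha_G=\sum_{j=1}^m(1-P_{e_j})\alpha_G .
\end{equation}
For the decomposition $(e,1-e)$ the same description gives
\begin{equation}\label{two}
(1-P_e)\alpha_{G_e}=Q_e\alpha_{G_e},\qquad \alpha_{G_e}=Q_e\alpha_{G_e}+Q_{1-e}\alpha_{G_e}.
\end{equation}
Moreover, $\Gamma(1-e)$ acts trivially on $Q_eE$. So~\eqref{HS} shows that inflation along the projection $G_e\to\Gamma(e)$ is an isomorphism
\begin{equation}\label{inf}
H^n(\Gamma(e);Q_eE)\cong H^n(G_e;Q_eE).
\end{equation}

\smallskip
\emph{Step 3: $\alpha$ vanishes on a diagonal subgroup.}
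By Theorem~\ref{bourgain} we can choose $m\geq2$ with $192\,m^2w_m<1$. Identify $\Gamma$ with $\GL_m(L)$, and let
$$
D=\{\mathrm{diag}(g,\dots,g):g\in L^\times\}.
$$
This subgroup commutes with $\Mat_m(\F_2)$. Hence $D\leq G_e$ for every rank one idempotent $e\in\Mat_m(\F_2)$, and $D$ commutes with $P_e$ and $Q_e$.

Let $(e_1,\dots,e_m)$ be a decomposition into such idempotents. Its stabilizer contains $D$. Restricting~\eqref{sum} and~\eqref{two} to $D$ gives
$$
\alpha_D=\sum_{j=1}^mQ_{e_j}\alpha_D .
$$
Take the mean of this identity over all conjugates of the decomposition under $\GL_m(\F_2)$. That group is transitive on rank one idempotents, so we obtain $\alpha_D=m\overline Q\alpha_D$. Hence
$$
\big(1-m^2\overline Q^{\,2}\big)\alpha_D=0.
$$
By Lemma~\ref{small} and the choice of $m$, the operator $1-m^2\overline Q^{\,2}$ is invertible on $E$. It commutes with $D$, so it acts invertibly on $H^n(D;E)$. Therefore $\alpha_D=0$.

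\smallskip
\emph{Step 4: conclusion.}
Let $e=E_{11}$. The projection $G_e\to\Gamma(e)$ maps $D$ isomorphically onto $\Gamma(e)$. By~\eqref{inf}, restriction to $D$ is then injective on $H^n(G_e;Q_eE)$. Since $Q_eE$ is a direct summand of $E$ as a $G_e$-module, Step~3 gives $Q_e\alpha_{G_e}=0$.

The idempotent $1-e$ is conjugate to $e$ by Lemma~\ref{conj}(b), and conjugation acts trivially on $H^n(\Gamma;E)$. With Lemma~\ref{proj}(b) this gives $Q_{1-e}\alpha_{G_e}=0$ as well. So $\alpha_{G_e}=0$ by~\eqref{two}, and $\alpha=0$ by Step~1.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Property $[\mathrm{T}_n]$ is the Hilbert space case of Theorem~\ref{main}. Isometries of a Banach space are real affine, so the fixed point property is the case $n=1$.

For manifolds we use torsion, as in~\cite{CK}. The group $\Gamma=\EL_3(L)$ contains the infinite elementary abelian $2$-group $x_{12}(L)$. Every non-trivial element $x_{12}(r)$ normally generates $\Gamma$: if $arb=1$, then taking commutators with $x_{31}(a)$ and then with $x_{21}(b)$ produces $x_{31}(1)$. In particular $\Gamma$ has no non-trivial finite quotient, so it preserves each component of a compact manifold on which it acts. On a given connected compact manifold~\cite{MS}, or on a given contractible manifold (by Smith theory, see~\cite{BV}), the group $(\Z/2)^k$ cannot act faithfully once $k$ is large. Hence some $x_{12}(r)\neq1$ acts trivially, and then so does $\Gamma$.
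\end{proof}

\begin{rem}\label{sharp}
No weaker condition on the finite-dimensional subspaces of $E$ would do, for any infinite group $G$. Let $\ell^1_0(G)$ be the space of summable functions on $G$ with sum zero. The cocycle $g\mapsto\delta_g-\delta_1$ is not a coboundary, because $\ell^1(G)$ has no non-zero invariant vector. Thus $H^1(G;\ell^1_0(G))\neq0$, and $\ell^1_0(G)$ is finitely representable in every Banach space of trivial type.
\end{rem}

\begin{thebibliography}{KMcC}
\bibitem[ABC]{ABC} P. Ara, M. Brustenga, G. Corti\~nas, \emph{$K$-theory of Leavitt path algebras}, M\"unster J. Math. 2 (2009).
\bibitem[AGP]{AGP} P. Ara, K. Goodearl, E. Pardo, \emph{$K_0$ of purely infinite simple regular rings}, $K$-Theory 26 (2002).
\bibitem[BS]{BS} U. Bader, R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, preprint (2023).
\bibitem[Be]{Be} G. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. 200 (1974).
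\bibitem[Bo]{Bo} J. Bourgain, \emph{A Hausdorff--Young inequality for $B$-convex Banach spaces}, Pacific J. Math. 101 (1982).
\bibitem[BV]{BV} M. Bridson, K. Vogtmann, \emph{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. 86 (2011).
\bibitem[Br1]{Br} K. Brown, \emph{Cohomology of groups}, Springer, 1982.
\bibitem[Br2]{Br2} K. Brown, \emph{Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra 32 (1984).
\bibitem[Ch]{Ch} R. Charney, \emph{Homology stability for $\GL_n$ of a Dedekind domain}, Invent. Math. 56 (1980).
\bibitem[CK1]{CK} I. Chatterji, M. Kassabov, \emph{New examples of finitely presented groups with strong fixed point properties}, J. Topol. Anal. 1 (2009).
\bibitem[CK2]{CK2} I. Chatterji, M. Kassabov, \emph{Examples of finitely presented groups with strong fixed point properties and property (T)}, arXiv:2601.22907.
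\bibitem[DJ]{DJ} J. Dymara, T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).
\bibitem[EJ]{EJ} M. Ershov, A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).
\bibitem[Ga]{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).
\bibitem[KMcC]{KMcC} S. Krsti\'c, J. McCool, \emph{Presenting $\GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999).
\bibitem[La]{La} V. Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. 1 (2009).
\bibitem[Le]{Le} W. Leavitt, \emph{The module type of homomorphic images}, Duke Math. J. 32 (1965).
\bibitem[Lo]{Lo} L. Lov\'asz, \emph{On the Shannon capacity of a graph}, IEEE Trans. Inform. Theory 25 (1979).
\bibitem[MS]{MS} L. Mann, J. Su, \emph{Actions of elementary $p$-groups on manifolds}, Trans. Amer. Math. Soc. 106 (1963).
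\bibitem[Op1]{Op1} I. Oppenheim, \emph{Vanishing of cohomology with coefficients in representations in Banach spaces of groups acting on buildings}, Comment. Math. Helv. 92 (2017).
\bibitem[Op2]{Op2} I. Oppenheim, \emph{Averaged projections, angles between groups and strengthening of Banach property (T)}, Math. Ann. 367 (2017).
\bibitem[Pi]{Pi} G. Pisier, \emph{Sur les espaces de Banach qui ne contiennent pas uniform\'ement de $\ell^1_n$}, C. R. Acad. Sci. Paris 277 (1973).
\bibitem[ST]{ST} R. Sauer, W. Thumann, \emph{$L^2$-invisibility and a class of local similarity groups}, Compos. Math. 150 (2014).
\bibitem[SW]{SW} M. Szymik, N. Wahl, \emph{The homology of the Higman--Thompson groups}, Invent. Math. 216 (2019).
\end{thebibliography}

\end{document}
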